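\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{Ballistic rotor walks with uniform initial rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a rotor walk on $\Z^d$, every site sends the walker to its $2d$ neighbors in a fixed cyclic order $\sigma$. If the initial rotors are independent and uniform, no direction is favored at any site, and the walk has been expected to be diffusive for $d\geq3$. We show that it can be ballistic. We define an explicit integer vector $c(\sigma)$, which is nonzero for about $86\%$ of all cyclic orders when $d$ is large. For these orders the walk has the almost sure velocity $(2d)^{-4}c(\sigma)+O(d^{-5})\neq0$. This gives a negative answer to a question of Bou-Rabee and Peres.
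\end{abstract}

\noindent\textbf{Keywords:} rotor walk, Eulerian walker, ballisticity, regeneration times, capacity.

\smallskip
\noindent\textbf{Mathematics Subject Classification:} 60K37; 60K35; 82C41.

\section{Introduction}

In a rotor walk, each site of a graph sends the walker to its neighbors in turn. The cyclic order in which the neighbors are served is the \emph{rotor mechanism}, and the \emph{rotor} at a site records the current position in this order. The model was introduced in \cite{PDDK} under the name Eulerian walker, and it is often viewed as a derandomized simple random walk; see \cite{HLMPPW,HP}. When the initial rotors are independent and uniformly distributed, we speak of the \emph{uniform rotor walk}.

The long-time behavior depends strongly on the initial rotors. Every lattice $\Z^d$ has recurrent configurations \cite{AH12}. For $d\geq3$, aligned rotors \cite{FGLP} and rotors drawn from the wired spanning forest \cite{Chan} give transient walks. The uniform rotor walk is well understood on regular trees \cite{AH11,HS}. On $\Z^d$ it was predicted in \cite{PDDK} to spread like $t^{1/3}$ for $d=2$, and diffusively for $d\geq3$. Its range at time $t$ has size at least of order $t^{d/(d+1)}$, as for any initial rotors \cite{FLP}. Bou-Rabee and Peres \cite{BP} recently proved the planar prediction for the clockwise mechanism. They ask \cite[Section 7]{BP} whether, for a fixed translation-invariant mechanism on $\Z^d$ with $d>2$, the uniform rotor walk converges to Brownian motion under diffusive scaling.

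In this paper we show that the answer is no. In high dimensions the uniform rotor walk has a nonzero velocity for most mechanisms, although for every $k$ the $k$-th exit prescribed by each rotor is uniformly distributed. The transient example in \cite[Proposition 1.3]{BP} is of a different nature, since there pendant vertices are used to bias the initial rotors. The nearest analogue that we know is in \cite{BSZ}, where random walks in random environments with zero mean local drift and nonzero velocity are constructed.

The proof has two parts. We first compute the drift over a bounded number of steps. It vanishes exactly on the covering tree of $\Z^d$, and its leading term comes from paths around a single unit square. We then show that this small drift persists forever. For this we use an induction on scales in the spirit of Elboim and Sly \cite{ES}, and the idea of Elboim and Kozma \cite{EK} that a walk which accumulates capacity has many chances to escape from its past. The results of \cite{EK} and of its extension \cite{CT} concern weakly reinforced walks whose symmetries exclude a drift, and they do not apply here. We run the induction on Kesten's irreducible bridges \cite{Kesten}, which leads to regeneration times as in \cite{SZ}.

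Our main result is Theorem \ref{thm:main}. It has the following consequence.

\begin{theorem}\label{thm:intro}
Let $(X_t)$ be the uniform rotor walk on $\Z^d$.
\begin{enumerate}[(a)]
\item For all large $d$ and the cyclic order $e_1,-e_1,e_2,e_3,\dots,e_d,-e_2,-e_3,\dots,-e_d$, almost surely $X_t/t\to v$, where
\[
\Big|v-\frac{e_1-e_2}{(2d)^4}\Big|_\infty=O(d^{-5}).
\]
\item As $d\to\infty$, the proportion of cyclic orders for which $X_t/t$ converges almost surely to a nonzero constant is at least $1-\mathrm e^{-2}-o(1)$.
\end{enumerate}
For these orders $|X_t|/\sqrt t\to\infty$, so the walk has no diffusive scaling limit.
\end{theorem}

\section{Preliminaries}

Throughout, $D=2d$, and $d$ is assumed to be sufficiently large. Constants $C$, and the constants in $O(\cdot)$, do not depend on $d$ or on the mechanism. They may depend on parameters that are fixed before $d$ is chosen. For vectors, $O(\cdot)$ refers to the maximum norm.

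\subsection{Rotor walks}

Let $\Dir=\{\pm e_1,\dots,\pm e_d\}$ be the set of \emph{directions}, and let $\sigma$ be a cyclic permutation of $\Dir$. Each site $x$ carries a rotor $\mathsf r(x)\in\Dir$, and initially these are independent and uniform. A walker at $x$ replaces $\mathsf r(x)$ by $\sigma\mathsf r(x)$ and then steps in this new direction. We write $(X_t)_{t\geq0}$ for the walk started at $0$, and $(\F_t)$ for its filtration. The step at time $t$ is $X_{t+1}-X_t$.

The first departure from a site is called a \emph{free} step, and all later departures are \emph{forced}. The free steps $\zeta_1,\zeta_2,\dots$ are independent and uniform on $\Dir$. A forced step equals $\sigma$ applied to the previous departure from the same site. Thus $X$ is a function of $(\zeta_k)$. The \emph{$k$-th block} consists of $\zeta_k$ and the forced steps made before $\zeta_{k+1}$. Let $\Delta_k$ be its displacement and $\theta_k$ its number of steps.

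We write $\dist$ for the graph distance on $\Dir$ in which $e$ is joined to $\sigma e$ and to $-e$. All degrees in this graph are at most three.

A path $\omega=(\omega_0,\dots,\omega_n)$, of length $|\omega|=n$, is \emph{admissible} if it obeys the rule for forced steps. Paths are considered up to translation, unless a starting point is specified. The \emph{weight} of an admissible path is
\[
\wt(\omega)=D^{-\#\{\omega_0,\dots,\omega_{n-1}\}}=\P[X[0,n]=\omega].
\]
More generally, if $\omega$ starts at $X_t$ and avoids $X[0,t-1]$, then $\wt(\omega)$ is the conditional probability given $\F_t$ that the walk follows $\omega$. Self-avoiding paths are admissible, and so are subpaths of admissible paths.

The following estimate is of the kind used in \cite{FLP}.

\begin{lemma}\label{lem:time}
An admissible path that visits $n$ sites has length at most $3Dn^2$.
\end{lemma}
\begin{proof}
Let $k(x)$ be the number of departures from $x\in\Z^d$. Each directed edge out of $x$ is used between $k(x)/D-1$ and $k(x)/D+1$ times. If $\max k>3Dn$, then two consecutive values $a<a'$ of the function $k$ differ by more than $3D$. The net flow out of the finite set $\{k\geq a'\}$ then exceeds $1$ along each of its boundary edges. This is impossible for a single path.
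\end{proof}

We call $c\in[1,n]$ a \emph{cut time} of $\omega$ if $\omega[0,c-1]$ and $\omega[c,n]$ are disjoint. In this case $\wt(\omega)=\wt(\omega[0,c])\wt(\omega[c,n])$. The path is \emph{$b$-split} if any $b$ consecutive integers in $[1,n]$ contain a cut time.

Suppose that the first cut time $c$ after $j$ satisfies $c\leq j+b$. Let $\pi(\omega,j)$ be the loop erasure of $\omega[j,c]$, followed by $\omega[c,n]$. This path is admissible. It starts at $\omega_j$, and afterwards it visits only sites of $\omega[j+1,n]$.

\begin{lemma}\label{lem:repair}
For every path $\pi$, the sum of $\wt(\omega)$ over all such pairs $(\omega,j)$ with $|\omega|\leq n$ and $\pi(\omega,j)=\pi$ is at most $n^3D^b\wt(\pi)$.
\end{lemma}
\begin{proof}
The part of $\omega$ after time $c$ is a final segment of $\pi$. There are at most $n$ choices for it, and its weight is at most $D^b\wt(\pi)$. There are at most $n$ choices for each of $c$ and $j$. Finally, the admissible paths $\omega[0,c]$ of length $c$ have total weight one.
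\end{proof}

\subsection{Bridges and regeneration times}

Fix a linear function $\ell(x)=\pm x_1\pm\dots\pm x_d$, whose signs will be chosen later. We call $\ell(x)$ the \emph{level} of $x$. A path is \emph{positive} if it never goes below its initial level. A \emph{bridge} is a positive admissible path of length at least one whose last site is strictly higher than all its other sites. A concatenation of bridges is a bridge, and the weights multiply.

A \emph{piece} is a bridge that is not a concatenation of two bridges. Every bridge decomposes uniquely into pieces. The $d$ single steps that increase the level are the \emph{trivial} pieces. Their total weight is $1/2$.

A time $t\geq1$ is a \emph{regeneration time} of a path $\omega$ if $\ell(\omega_i)<\ell(\omega_t)\leq\ell(\omega_j)$ whenever $i<t\leq j\leq|\omega|$. Let $w_t$ be the total weight of the pieces of length $t$, and set
\begin{gather*}
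\delta(n)=1-\sum_{t\leq n}w_t,\qquad \beta_n=\P\big[X[0,n]\text{ is positive}\big],\\
\eps(n)=\P\big[X[0,2n]\text{ has no regeneration time in }[1,n]\big].
\end{gather*}

\begin{lemma}\label{lem:renewal}
Let $N\geq n\geq1$.
\begin{enumerate}[(a)]
\item The probability that $X[0,N]$ is positive and has no regeneration time in $[1,n]$ is at most $\delta(n)$. In particular $\delta(n)\geq0$.
\item $\beta_n-\beta_{n+1}\leq\delta(n)$.
\item $\delta(n)\beta_{2n}\leq2\eps(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Decomposing at the first regeneration time, we see that the probability in (a) equals $\beta_N-\sum_{t\leq n}w_t\beta_{N-t}$. This is at most $\beta_N\delta(n)$, which proves (a).

If the level first becomes negative at time $n+1$, then $X[0,n]$ is positive and has no regeneration time. This gives (b).

For $N=2n$ the probability in (a) is at least $\delta(n)\beta_{2n}-(\beta_n-\beta_{2n})$. Both this probability and $\beta_n-\beta_{2n}$ are at most $\eps(n)$, and (c) follows.
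\end{proof}

\section{The velocity of the uniform rotor walk}

For a cyclic order $\sigma$ we define the following vector in $\Z^d$, where $p$ ranges over $\Dir$:
\begin{equation}\label{eq:c}
c(\sigma)=\sum_{\sigma p=-p}\big(p-\sigma(-p)\big)
+2\sum_{\sigma^2p=-p}\sigma(-\sigma p)
+\sum_{\substack{\sigma^2p=-p\\ \sigma^3p=-\sigma p}}\big(\sigma p+\sigma^4p\big).
\end{equation}
Its coordinates are bounded by an absolute constant.

\begin{theorem}\label{thm:main}
There are constants $d_0$ and $C$ with the following property. If $d\geq d_0$ and $c(\sigma)\neq0$, then there is a deterministic vector $v\neq0$ such that
\[
\lim_{t\to\infty}\frac{X_t}{t}=v\quad\text{almost surely},\qquad
\big|v-D^{-4}c(\sigma)\big|_\infty\leq CD^{-5}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
For the order in (a), the only term in \eqref{eq:c} comes from $p=e_1$, and $c(\sigma)=e_1-e_2$.

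For (b), choose $\sigma$ uniformly, and call $p$ \emph{short} if $-p\in\{\sigma p,\sigma^2p\}$. The $k$-th factorial moment of the number of short directions tends to $2^k$. Hence a short direction exists with probability tending to $1-\mathrm e^{-2}$. The expected number of pairs of distinct short directions at distance at most $12$ is $O(1/D)$. If there is no such pair, then the last sum in \eqref{eq:c} is empty. The other terms are nonzero and involve disjoint sets of coordinates, so they cannot cancel.
\end{proof}

\begin{remark}\rm
The drift has a local cause. Two consecutive exits from a site can run along adjacent sides of a square, except when they are opposite to each other. So if $\sigma p=-p$, the sites left in direction $p$ or $-p$ are revisited slightly less often than the others. We do not compute $d_0$, and we make no claim about small $d$ or about orders with $c(\sigma)=0$.
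\end{remark}

\subsection{The drift}

\begin{proposition}\label{prop:drift}
For fixed $n\geq4$ we have $\E[\Delta_n]=D^{-4}c(\sigma)+O(D^{-5})$ and $\E[\theta_n]=1+O(D^{-1})$.
\end{proposition}
\begin{proof}
The first $n$ blocks visit only $n+1$ sites. Since $D>n$, no site is left more than $n$ times and no directed edge is used twice. In particular $\theta_n\leq n^2$. Join $i,j\in\{1,\dots,n\}$ if $\dist(\zeta_i,\zeta_j)\leq2n+1$, and call the connected components \emph{clusters}. Each site, and each step from it, is assigned the cluster of the free step made at that site. Steps in different clusters are orthogonal.

The \emph{excess} is $n$ minus the number of clusters. If it is zero there are no forced steps, and this proves the claim about $\theta_n$. For the claim about $\Delta_n$ it suffices to show that
\begin{equation}\label{eq:sum}
\E[\Delta_1+\dots+\Delta_n]=(n-3)D^{-4}c(\sigma)+O(D^{-5}),\qquad n\geq3.
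\end{equation}

\emph{Comparison with the tree.} Let $\widetilde X$ be the rotor walk on the covering tree of $\Z^d$, whose edges are labeled by directions, driven by the same sequence $(\zeta_k)$. For $k\geq2$ write $\zeta_k=\sigma^{j_k}(-a_k)$, where $a_k$ is the step by which the $k$-th vertex was first entered and $j_k\in\Z/D\Z$. The $j_k$ are independent of $\zeta_1$. By induction, they determine which steps are free. They also determine, for each step, a bijection of $\Dir$ that maps $\zeta_1$ to this step. So given the $j_k$, every step of $\widetilde X$ is uniform.

Hence the left side of \eqref{eq:sum} equals $\E[Y]$, where $Y$ is the displacement of $X$ minus the displacement of $\widetilde X$ over the first $n$ blocks. The two walks make the same steps until the \emph{closing}. This is the first time at which $\widetilde X$ enters a new vertex with the same projection as an earlier one. Thus $Y$ is the sum of the forced steps of $X$ after the closing, minus the corresponding sum for $\widetilde X$.

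The geodesic between the two vertices projects to a directed cycle $\mathcal C$, and the walk has traversed all its edges in their direction. A cluster that meets $\mathcal C$ contains at least two of its sites. So the excess is at least $|\mathcal C|/2$. The probability that the excess is at least $4$ and that a given coordinate is used is $O(D^{-5})$. We may therefore add or discard such events at will.

\emph{Plain closings.} Call the closing \emph{plain} if $\mathcal C$ is a square traversed by four consecutive free steps $e,f,-e,-f$ from a site $x$. The first forced step after it is $\sigma e$. Suppose that $x$ is the $k$-th site. For $k=1$ this event has probability $D^{-4}$. For $k\geq2$ its probability is
\[
D^{-4}\big(1-2/D+O(D^{-2})\big).
\]
Indeed, in the tree each of $x+e$ and $x+f$ is the parent of $x$ with probability $1/D$. Any other earlier visit to the square, or an earlier closing, imposes at least two constraints on $\zeta_1,\dots,\zeta_{k-1}$. There are $D-2$ choices of $f$ for each $e$, and $\sum_e\sigma e=0$. So these steps $\sigma e$ contribute $O(D^{-5})$ to $\E[Y]$.

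We now list all other terms of $Y$ when the excess is at most $3$.

\emph{Case 1: $\mathcal C$ is a hexagon.} Its sites form three clusters of size two, and all other clusters are singletons. So $\mathcal C$ is traversed by six consecutive free steps. If the first one is $e$, then $Y=\sigma e$.

\emph{Case 2: $\mathcal C$ is a square meeting two clusters.} No corner can be left along both of its sides. Hence the walk first meets $\mathcal C$ at a corner $x$, and goes around it by steps $e,f,-e,-f$. At most one unit of excess remains. If the closing is not plain, this unit is spent on an excursion $g,-g$ from one corner, where $\sigma g$ is the side leaving that corner. Then $Y=\sigma e$. If the closing is plain, a further forced step requires one of the following events, each of which uses up the remaining unit.
\begin{itemize}
\item The site $x$ was entered by the free step $-\sigma e$. Then $X$ goes back along this edge and makes the forced step $\sigma(-\sigma e)$.
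\item A free step of $X$ reverses the forced step $\sigma e$. The next step is $\sigma^2e$.
\item A free step of $\widetilde X$ reverses the closing step $-f$. The next step is $\sigma(-f)$.
\item One of the walks makes two consecutive free steps $h,-h$ after the closing, in a new cluster. The next step is $\sigma h$.
\end{itemize}
In each case the last forced step leads to a new site, since otherwise the excess would be larger.

Every term in Cases 1 and 2 has the form $\pm\psi(r)\mathbf 1_{E_r}$, where $r$ is one of $e,f,h$ and $\psi$ is a fixed bijection of $\Dir$. The event $E_r$ fixes the value of $r$ and three relations that express one $\zeta_i$ through another. Apart from this it only requires the clusters to be distinct. Thus $\P[E_r]=\kappa D^{-4}+O(D^{-5})$, with $\kappa$ independent of $r$. Since $\sum_r\psi(r)=0$, these terms contribute $O(D^{-5})$.

\emph{Case 3: $\mathcal C$ is a square inside one cluster.} All other clusters are singletons. So the four corners are left by four consecutive free steps along the square, and the walk never returns once it has left the square. Let $x$ be the first corner, $e$ the first step, and $f$ the other side at $x$. The walk either goes around the square, or it turns back at one of $x+e$, $x+e+f$, $x+f$. If it turns back, forced steps must carry it to $x$ and then along $f$. Turning back a second time makes it leave the square. This gives the following terms of $Y$, where the step $\sigma e$ after a plain closing has already been counted.
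\[
\begin{array}{l|l|c}
\text{steps up to the closing}&\text{condition}&\text{term}\\\hline
e,f,-e,-f&\sigma e=f&\sigma(-f)\\
e,-e,f,e,-f&\sigma e=f&\sigma(-e)\\
e,f,-e,-f&\sigma e=f,\ \sigma(-f)=e&\sigma(-e)\\
e,f,-f,-e,f,e&\sigma e=f,\ \sigma f=-e&\sigma(-f)\\
e,f,-e,-f&\sigma e=f,\ \sigma(-f)=e,\ \sigma(-e)=-f&\sigma f\\
e,f,-e,e,-f,-e,f&\sigma e=f,\ \sigma f=-e,\ \sigma(-e)=-f&f
\end{array}
\]
Each such path can start at $n-3$ indices. At each index it has probability $D^{-4}(1+O(1/D))$, and each coordinate appears in boundedly many terms. Since $f$ is orthogonal to $e$, the first two rows add up to
\[
\sum_{\sigma e\neq-e}\big(\sigma(-\sigma e)+\sigma(-e)\big)
=-\sum_{\sigma e=-e}\big(\sigma e+\sigma(-e)\big)
=\sum_{\sigma e=-e}\big(e-\sigma(-e)\big).
\]
The third and fourth rows, with $p=-f$ and $p=e$ respectively, give the second sum in \eqref{eq:c}. The last two rows, with $p=-e$ and $p=e$, give the third sum. This proves \eqref{eq:sum}.
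\end{proof}

\subsection{Polynomial times}

Up to any time that is polynomial in $D$, the walk has bounded memory.

\begin{lemma}\label{lem:memory}
For every $K$ there is $M$ such that, with probability at least $1-D^{-K}$, up to time $D^K$ no site is visited more than $M$ steps after its first visit.
\end{lemma}
\begin{proof}
Let $\tau$ be the first time at which this property fails. Before $\tau$, each step is within distance $M$ of the free step made at the same site, and no directed edge is used twice. Fix $s<t-M$. We estimate the probability that $\tau=t$ and that $X_t$ was first visited at time $s$.

Put $t_0=\max(t-3M,0)$. If $s\leq t_0$, we may assume that $|X_s-X_{t_0}|_1\leq3M$. Call a free step at a time $r\in[t_0,t)$ \emph{ordinary} if
\begin{itemize}
\item it is at distance more than $2M+2$ from all steps made at times in $[r-3M,r)$, and
\item in the case $s\leq t_0$, it is orthogonal to $X_s-X_{t_0}$.
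\end{itemize}
Given the past, a free step fails to be ordinary with probability $O(1/D)$.

Let $V$ be the set of sites visited at times in $[t-M,t)$. Then $|V|\geq\sqrt M-1$, and all these sites were first visited at or after time $t_0$. Suppose that the free step $e$ from a site of $V$, made at time $r$, is ordinary. We claim that the step $-e$ occurs in $(r,t)$. If $r\geq s$, then $X_r$ and $X_s=X_t$ agree in the coordinate of $e$, and the claim follows. If $r<s$, then $X_r$ is visited again in $[t-M,t)$, and the claim follows again.

Let $y$ be the site from which the first such step $-e$ is made. It differs in the coordinate of $e$ from all sites of $X[r-M,r]$, so it was first visited after time $r$. The free step from $y$ is within distance $M+1$ of $e$, and so it is not ordinary. Different ordinary steps $e$ lead to different sites $y$.

Hence at least $|V|/2$ free steps in $[t_0,t)$ are not ordinary. This has probability $O(D^{-(\sqrt M-1)/2})$. We sum over $s$ and $t$ and take $M$ large.
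\end{proof}

\begin{proposition}\label{prop:poly}
For every $K$ there are $b=b(K)$ and a vector $u=D^{-4}c(\sigma)+O(D^{-5})$ such that, with probability at least $1-D^{-K}$,
\begin{enumerate}[(i)]
\item the path $X[0,D^K]$ is $b$-split;
\item $|X_t-X_s-(t-s)u|_\infty\leq D\sqrt{t-s}$ for all $0\leq s<t\leq D^K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $X^{(j)}$ be the walk driven by $\zeta_j,\zeta_{j+1},\dots$. Take $M$ from Lemma \ref{lem:memory} with exponent $3K$, and assume that the conclusion of the lemma holds for all $X^{(j)}$ with $j\leq2D^K$. Then every block has at most $M+1$ steps.

Call $j$ \emph{isolated} if $\dist(\zeta_i,\zeta_j)>M+1$ whenever $0<|i-j|\leq2M$. Suppose that an isolated step $\zeta_j$ is made at time $r$. During $[r-M,r+M]$, only the site $X_r$ can be left in a direction $\pm\zeta_j$. So $X[r-M,r]$ and $X[r+1,r+M]$ differ in this coordinate, and $r+1$ is a cut time. After it, the walk is a translate of $X^{(j+1)}$. The same holds for each walk $X^{(i)}$ with $i\leq j$.

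An index fails to be isolated with probability $O(1/D)$, and these events are independent for indices more than $4M$ apart. So there is a constant $n\geq4$ such that, outside an event of probability $D^{-2K}$, any $n-1$ consecutive indices up to $2D^K$ include an isolated one. This gives (i).

It also shows that, for $k\geq n$, the $k$-th block of $X$ equals the $n$-th block of $X^{(k-n+1)}$. The latter blocks form a stationary sequence, with bounded lengths and a bounded range of dependence. Put $u=\E[\Delta_n]/\E[\theta_n]$, which has the stated form by Proposition \ref{prop:drift}. We apply Hoeffding's inequality to displacement minus $u$ times length, separately on each residue class of $k$ modulo $n$. A union bound over intervals and coordinates gives (ii), with an error probability that decays exponentially in $D$.
\end{proof}

From now on assume that $c(\sigma)\neq0$. Set
\[
b_0=b(14),\qquad L_0=D^{b_0+70}.
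\]
We will fix a constant $K\geq2b_0+160$ in Section \ref{sec:end}. With $u$ the corresponding vector, we choose the signs in $\ell$ so that $\ell(u)=|u|_1\geq D^{-4}/2$.

\begin{corollary}\label{cor:base}
We have $\eps(L_0)\leq2D^{-K}$ and $\delta(L_0)\leq8D^{b_0+53-K}$.
\end{corollary}
\begin{proof}
Let $m=D^{13}$, and let $G$ be the event in (ii). On $G$ we have $\ell(X_t)>\ell(X_s)$ whenever $s+m\leq t\leq D^K$.

So with probability at least $1/2$, the path $X[0,3m]$ is $b_0$-split and attains its lowest level at some time $j<m$. Then $\pi(X[0,3m],j)$ is positive, and its length lies in $[m,3m]$. Lemma \ref{lem:repair} gives
\[
\tfrac12\leq(3m)^3D^{b_0}\cdot3m\beta_m,\qquad\text{so that}\qquad\beta_m\geq D^{-b_0-53}.
\]
Moreover $\beta_{2L_0}\geq\beta_m-D^{-K}\geq\beta_m/2$.

Put $t_0=0$, and let $t_{i+1}$ be the first time after $t_i+m$ at which the level sets a strict record. On $G$ we have $t_{i+1}\leq t_i+2m$ as long as $t_i\leq L_0$. Given $\F_{t_i}$, the path $X[t_i,t_i+m]$ is positive with probability $\beta_m$. If this happens and $G$ holds, then $t_i$ is a regeneration time of $X[0,2L_0]$. Hence
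\[
\eps(L_0)\leq D^{-K}+(1-\beta_m)^{L_0/4m}\leq2D^{-K}.
\]
Lemma \ref{lem:renewal}(c) gives the bound on $\delta(L_0)$.
\end{proof}

\subsection{The bridge chain}

In this section and the next we fix integers $\lambda\geq L_0$, $b\leq\lambda$ and $L$. We put $\rho=\lceil L^{1/100}\rceil$. Let $\mu$ be the probability measure proportional to $\wt$ on the pieces of length at most $\lambda$. We assume the following.
\begin{enumerate}[(H1)]
\item $D^b\lambda^{100}\leq\rho$ and $L\leq \mathrm e^\lambda$.
\item $\delta(\lambda)\leq L^{-100}$ and $\sum_\omega\mu(\omega)|\omega|^6\leq3L_0^6$.
\item The pieces of length at most $\lambda$ that are not $b$-split have total weight at most $\lambda^{-100}$.
\end{enumerate}
In particular $\wt\leq\mu\leq2\wt$ on the support of $\mu$.

The \emph{chain} from $z$ is the infinite path from $z$ obtained by concatenating independent pieces with law $\mu$. The last site of a piece is counted as a site of the next piece. Let $S_k$ be the displacement after $k$ pieces.

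Each piece is trivial with probability at least $1/2$, and it is then uniform among $d$ basis vectors. Let $q(n)$ be the largest atom of a sum of $n$ independent vectors of this kind. Then $q$ is nonincreasing and $q(n)\leq n!\,d^{-n}$. Merging the coordinates into $6001$ groups of nearly equal size shows that $q(n)\leq Cn^{-3000}$. Consequently
\begin{equation}\label{eq:Q}
Q(k):=\max_x\P[S_k=x]\leq C(k+1)^{-3000}.
\end{equation}

Put $k_0=10(b_0+70)$. A set $B$ is \emph{thin at level $a$} if it has at most one site on each of the levels $a,\dots,a+k_0-1$, and if for every $h\geq1$ it has at most $9L_0h^2$ sites on the levels $a,\dots,a+h-1$.

\begin{lemma}\label{lem:thin}
If $z\notin B$ and $B$ is thin at level $\ell(z)$, then the chain from $z$ avoids $B$ with probability at least $2^{-k_0-1}$.
\end{lemma}
\begin{proof}
Condition on the first $k_0$ pieces being trivial, which has probability at least $2^{-k_0}$. These pieces meet $B$ with probability at most $k_0/d$.

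For $k\geq k_0$, let $N_k\geq k_0$ be the number of trivial pieces among the first $k$. Let $H_k$ be the total length of the first $k+1$ pieces. Given everything except the directions of these $N_k$ trivial pieces, piece number $k+1$ meets $B$ with probability at most $9L_0H_k^3q(N_k)$.

By (H2) we have $\E[H_k^6]\leq3(k+1)^6L_0^6$. Also $\E[q(N_k)^2]\leq Cd^{-k_0}k^{-3000}$. By the Cauchy--Schwarz inequality, the sum of the hitting probabilities over $k$ is at most $CL_0^4d^{-k_0/2}$, which tends to zero.
\end{proof}

Next we introduce a notion of capacity. Let $Z\subset\Z^d$ with $|Z|\leq3L$, and let $\phi(y)$ be the probability that the chain from $y$ avoids $Z$. For $z\in Z$ put
\[
\nu(z)=\sum_\omega\mu(\omega)\sum_{j<|\omega|}
\mathbf 1\big\{z+\omega_i-\omega_j\notin Z\text{ for }j<i<|\omega|\big\}\,
\phi(z+\omega_{|\omega|}-\omega_j).
\]
Let $\nu'(z)$ be the same sum restricted to $b$-split pieces. We regard $\nu$ and $\nu'$ as measures on $Z$, and note that $\nu(z)\leq\lambda$.

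Let $U,V\subset Z$, and let $I$ be a set of nonnegative integers. Decomposing according to the last visit to $Z$, we get
\begin{multline}\label{eq:last}
\sum_{z\in U}\P\big[\text{the last visit to $Z$ of the chain from $z$ is in $V$, during piece $k+1$ with }k\in I\big]\\
\leq\nu(V)\max_y\sum_{k\in I}\sum_{z\in U}\P[z+S_k=y].
\end{multline}
The maximum is at most $|I|$.

Only $b$-split pieces can be turned into escapes of the rotor walk at a small cost. The next lemma shows that they carry almost all of the capacity.

\begin{lemma}\label{lem:cap}
Let $A\subset Z$. Let $A^+$ be the set of sites of $Z$ that lie between $0$ and $\lambda^7$ levels above some site of $A$. Then
\[
\nu(A)\leq\nu'(A)+\lambda^{-90}\big(\nu(A^+)+1\big).
\]
\end{lemma}
\begin{proof}
Put $\Phi(x)=\sum_{z\in A}\phi(z+x)$. By (H3),
\[
\nu(A)-\nu'(A)\leq2\lambda^{-99}\max_{|x|_1\leq\lambda}\Phi(x).
\]
Let $\Gamma$ be an independent Poisson variable with mean $\lambda^5$. Clearly $\phi(y)\leq\E[\phi(y+S_\Gamma)]$.

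Among the first $\Gamma$ pieces, the numbers of trivial pieces of the $d$ kinds are Poisson with a common mean $a\geq\lambda^4$. They are independent of each other and of the nontrivial pieces. Outside an event of probability $2d\,\mathrm e^{-\lambda^2/3}$, they all lie within $a/\lambda$ of $a$. For such values, shifting the vector of counts by a vector of $\ell^1$ norm at most $\lambda$ lowers its probability by a factor of at most $(1-2/\lambda)^{-\lambda}\leq \mathrm e^3$. Hence, for $|x|_1\leq\lambda$,
\[
\phi(z+x)\leq\E[\phi(z+x+S_\Gamma)]\leq \mathrm e^3\,\E[\phi(z+S_\Gamma)]+2d\,\mathrm e^{-\lambda^2/3}.
\]

For $z\in A$, the quantity $\E[\phi(z+S_k)]$ is the probability that the last visit to $Z$ occurs in one of the first $k$ pieces. If $k\leq2\lambda^5$, this visit is in $A^+$. So \eqref{eq:last} gives $\sum_{z\in A}\E[\phi(z+S_k)]\leq k\,\nu(A^+)$ for such $k$. Since $|A|\leq3\mathrm e^\lambda$, we obtain $\Phi(x)\leq50\lambda^5\nu(A^+)+1$, and the lemma follows.
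\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Under (H1)--(H3), both $\eps(L)$ and $\delta(L)$ are at most $\exp(-\lambda^3/2)$.
\end{proposition}

We will divide time into \emph{runs}, in which the walk behaves like the chain, and \emph{gaps} between them. Runs rarely end, so there are few gaps. A site discovered during a gap gives a chance to start a run that is bounded below in terms of its capacity. Hence the gaps are short.

A \emph{marker} is a sequence of pieces $\omega^0,\dots,\omega^\lambda$ with the following properties:
\begin{itemize}
\item the pieces $\omega^0,\dots,\omega^{k_0+1}$ are trivial;
\item the steps $g,g'$ of $\omega^0,\omega^1$ satisfy $\sigma g'\neq-g$;
\item $|\omega^j|\leq L_0j$ for $1\leq j\leq\lambda$.
\end{itemize}
By (H2), a sequence of $\lambda+1$ independent pieces with law $\mu$ is a marker with probability at least $2^{-k_0-4}$.

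An admissible path is \emph{regular} if it is positive, if its regeneration times cut it into pieces of length at most $\lambda$ and a remainder of length at most $\lambda$, and if any $\lambda^3$ consecutive pieces among these contain a marker. A regular path spends at most $2\lambda$ times on any level. It never descends by more than $\lambda$ levels.

Call $s$ a \emph{launch time} if $X[s,s+\rho]$ is positive and disjoint from $X[0,s-1]$. In that case let $\tau(s)$ be the first $t\geq s+\rho$ at which $X[s,t]$ is not regular or $X_t\in X[0,s-1]$.

\begin{lemma}\label{lem:fail}
For $s\leq2L$ we have $\P[s\text{ is a launch time and }\tau(s)\leq2L\mid\F_s]\leq L^{-3}$.
\end{lemma}
\begin{proof}
We may assume that $X_s$ is a new site. Then, until it hits $X[0,s-1]$, the walk after time $s$ agrees with an independent uniform rotor walk $W$ started at $X_s$. If $\tau(s)=s+n$ with $\rho\leq n\leq2L$, then one of the following occurs.
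\begin{itemize}
\item The path $W$ first goes below its initial level at time $n$. By Lemma \ref{lem:renewal}(b), this has probability at most $\delta(\lambda)$.
\item The path $W[0,n]$ is positive, and one of its pieces or its remainder is longer than $\lambda$. Summing over the starting time of that part and using Lemma \ref{lem:renewal}(a), we bound the probability by $3L\delta(\lambda)$.
\item The path $W[0,n]$ is positive and all its parts have length at most $\lambda$, but some $\lambda^3$ consecutive pieces contain no marker. Since $\wt\leq\mu$, this has probability at most $4L^2(1-2^{-k_0-4})^{\lambda^2/2}$.
\item The path $W[0,n]$ is regular and ends in $X[0,s-1]$. It then has at least $\rho/\lambda-1\geq L^{1/200}$ pieces. The possible remainders have total weight at most $2\lambda$. So the probability is at most $4L\lambda\sum_{k\geq L^{1/200}}Q(k)$.
\end{itemize}
Now sum over $n$, and use (H1), (H2) and \eqref{eq:Q}.
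\end{proof}

Set $a_1=0$. Given $a_i$, let $s_i$ be the first launch time with $s_i\geq a_i$, and put $a_{i+1}=\tau(s_i)$. The $i$-th \emph{gap} is the time interval $[a_i,s_i+\rho]$. The $i$-th \emph{run} is the interval $(s_i+\rho,a_{i+1})$. These intervals may be infinite. Whether $t$ lies in a gap is determined by $\F_t$.

Put $J=\lambda^3$ and $R=\lambda+\rho$. If $t$ lies in a gap, let $p_t$ be the conditional probability given $\F_t$ that $(t,t+\lambda]$ contains a launch time. For all other $t$ let $p_t=0$.

\begin{lemma}\label{lem:good}
With probability at least $1-(R+1)\mathrm e^{-J}$, at most $J$ gaps meet $[0,2L]$ and $\sum_{t\leq2L}p_t\leq6JR$.
\end{lemma}
\begin{proof}
Suppose that more than $J$ gaps meet $[0,2L]$. Then $\tau(s_i)\leq s_{i+1}$ and $\tau(s_i)\leq2L$ for all $i\leq J$. We sum over the values of $s_1,\dots,s_J$ and condition successively. By Lemma \ref{lem:fail}, the probability is at most $(3L)^JL^{-3J}\leq \mathrm e^{-J}$.

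Let $I_t$ be the indicator that $t$ lies in a gap and $(t,t+\lambda]$ contains a launch time. It is $\F_{t+R}$-measurable, and $\E[\mathrm e^{-I_t}\mid\F_t]\leq \mathrm e^{-p_t/2}$. So for each residue class modulo $R$,
\[
\E\Big[\exp\sum_t(p_t/2-I_t)\Big]\leq1,
\]
where $t\leq2L$ runs over the class. If $I_t=1$, then the gap containing $t$ ends by time $t+R$. So each gap contributes at most $2$ to $\sum_tI_t$ in each class. By Markov's inequality, the probability that there are at most $J$ gaps while $\sum_tp_t>6J$ in a given class is at most $\mathrm e^{-J}$.
\end{proof}

\begin{lemma}\label{lem:attempt}
Suppose that $z$ is first visited at a time $t$ in a gap. For every $Z\supset X[0,t]$, the associated measure $\nu'$ satisfies $\nu'(z)\leq4\lambda^5D^bp_t$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the set of admissible paths from $z$, of length at most $\lambda$, that avoid $Z$ between their first and last sites and end strictly above all their other sites. We apply Lemma \ref{lem:repair} to the pairs $(\omega,j)$ in the definition of $\nu'(z)$. This gives
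\[
\nu'(z)\leq2\lambda^3D^b\sum_{\pi\in\Pi}\wt(\pi)\,\phi(\pi_{|\pi|}).
\]
Continue $\pi$ by pieces of length at most $\lambda$, until their total length first reaches $\rho$. The continuations that avoid $Z$ have total weight at least $(1-\delta(\lambda))^\rho\phi(\pi_{|\pi|})\geq\phi(\pi_{|\pi|})/2$.

Given $\F_t$, the walk follows each of the resulting paths with probability equal to its weight. If it does, then $t+|\pi|$ is a launch time. These events are disjoint once $|\pi|$ and the length of the continuation are fixed, and there are at most $\lambda^2$ choices for these two numbers. So the sum over $\Pi$ is at most $2\lambda^2p_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
We show that, on the event of Lemma \ref{lem:good}, the path $X[0,2L]$ has a regeneration time in $[1,L]$. This part of the argument is deterministic.

For $T\leq2L$, let $Z$ be the set of sites visited up to time $T$. Let $A\subset Z$ consist of the sites first visited during a gap, and put $B=Z\setminus A$. Call a level \emph{used} if it is visited at a gap time $t\leq T$, and let $\Lambda\geq1$ be the number of used levels. They form at most $J$ intervals. The set $B$ has at most $2\lambda J=2\lambda^4$ sites on each level.

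By Lemmas \ref{lem:good} and \ref{lem:attempt} and by (H1), we have $\nu'(A)\leq\rho^2$. Also
\[
\nu(A^+)\leq\nu(A)+\lambda\cdot2\lambda^4(\Lambda+J\lambda^7).
\]
So Lemma \ref{lem:cap} gives
\begin{equation}\label{eq:upper}
\nu(A)\leq2\rho^2+\lambda^{-70}\Lambda.
\end{equation}

We will use the following observation twice. Let $I$ be an interval of more than $4\lambda$ levels. Suppose that $I$ contains neither the current level nor any level visited in an earlier gap. So far the walk can have crossed $I$ only during a run. A run never descends by more than $\lambda+1$ levels, so $I$ has been crossed at most once, and only upwards. A run that does not cross $I$ enters it by at most $\lambda+1$ levels. Thus, apart from $\lambda+1$ levels at each end, $I$ is either unvisited or visited by a single run, which crosses it.

\emph{Step 1: few levels are used.} Among the gaps, truncated at time $2L$, take one that adds the largest number $\Lambda_*$ of new used levels. Let $T$ be its last time, so that $\Lambda\leq J\Lambda_*$. We claim that $\Lambda_*<\rho^3$.

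Suppose not. The new levels, other than the level at which this gap starts, form at most $J+1$ intervals. Let $I$ be the longest one. Let $I'$ be $I$ with $\lambda^7$ levels removed at each end, so that $|I'|\geq\Lambda_*/(4\lambda^3)$. We apply the observation to $I$ at the start of the gap, and we look for sites $z\in A$ such that $B$ is thin at level $\ell(z)$.

If $I'$ was unvisited, then every level of $I'$ contains such a site. Here we use that, for $h>\lambda^6$, the set $B$ has at most $2\lambda^4h\leq h^2$ sites on any $h$ levels.

Otherwise one run has crossed $I$, and any $\lambda^5$ consecutive levels of $I'$ contain the initial level $a$ of one of its markers. Then $B$ is thin at each of the levels $a,a+1,a+2$. For $h\leq\lambda^6$ this follows from the definition of a marker, since all pieces have length at most $\lambda$. For larger $h$ it follows as before.

Before the gap, the only visited sites on these three levels are $x-g$, $x$ and $x+g'$, where $g,g'$ are the first two steps of the marker. The site $x$ has been left exactly once. During the gap the walk passes through level $a+1$. If it first does so at a site other than $x$, this site belongs to $A$. If it first does so at $x$, its next step is $\sigma g'\notin\{g',-g\}$, and this step leads to a site of $A$.

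In both cases we obtain a set $U\subset A$ of at least $\Lambda_*\lambda^{-9}$ sites, on distinct levels, at each of which $B$ is thin. By Lemma \ref{lem:thin}, the chain from any $z\in U$ makes its last visit to $Z$ in $A$ with probability at least $2^{-k_0-1}$. Since $0\leq\ell(S_k)\leq k\lambda$, the maximum in \eqref{eq:last}, with all $k\geq0$ allowed, is at most $\sum_k(k\lambda+1)Q(k)\leq C\lambda$. Hence $\nu(A)\geq\Lambda_*\lambda^{-11}$. Together with \eqref{eq:upper}, this gives $\Lambda_*\leq4\lambda^{11}\rho^2<\rho^3$, a contradiction.

\emph{Step 2: the gaps are short.} Now take $T=2L$. Step 1 gives $\Lambda\leq J\rho^3$, and then \eqref{eq:upper} gives $\nu(A)\leq\rho^3$. Let $V$ be the set of sites of $Z$ that lie between $0$ and $\rho\lambda$ levels above a used level. Then
\[
\nu(V)\leq\rho^3+2\lambda^5(\Lambda+J\rho\lambda)\leq\rho^4.
\]
The chain from a site of $A$ visits $Z$ after its first $\rho$ pieces with probability at most $3L\lambda\sum_{k\geq\rho}Q(k)\leq1/2$. So \eqref{eq:last} gives $|A|/2\leq\rho\,\nu(V)\leq\rho^5$.

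The gaps therefore visit at most $|A|+2\lambda^4\Lambda\leq\rho^6$ sites. By Lemma \ref{lem:time}, they contain at most $J(3D\rho^{12}+1)\leq L/2$ of the times in $[0,2L]$.

\emph{Step 3: a regeneration time.} At least $L/2$ of the times in $[0,L]$ belong to runs. So at least $L/(4\lambda^4)$ levels are visited by time $L$. One of them, say $a$, is at distance more than $10\lambda$ from all used levels and from $\ell(X_{2L})$.

By the observation, the levels within $8\lambda$ of $a$ are visited by a single run, which crosses them upwards. Its regular path has a regeneration time at a level in $(a-\lambda,a]$. This time is at most $L$, and it is a regeneration time of $X[0,2L]$. We conclude that $\eps(L)\leq(R+1)\mathrm e^{-J}$.

It remains to bound $\delta(L)$. Concatenate pieces of length at most $\lambda$ until the total length first reaches $2L$. This produces positive paths of at most $\lambda$ different lengths, with total weight at least $(1-\delta(\lambda))^{2L}\geq1/2$. Hence $\beta_{2L}\geq1/(2\lambda)$. Lemma \ref{lem:renewal}(c) now gives $\delta(L)\leq4\lambda(R+1)\mathrm e^{-J}$. Since $J=\lambda^3$ and $R\leq2\mathrm e^\lambda$, the proposition follows.
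\end{proof}

\subsection{The law of large numbers}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $b_1=b\big(101(b_0+70)\big)$, in the notation of Proposition \ref{prop:poly}. Define the scales
\[
L_1=\big(D^{b_1}L_0^{100}\big)^{100},\qquad L_{k+1}=\lceil\exp(L_{k-1}^2)\rceil\quad\text{for }k\geq1.
\]
Since $L_1$ is a fixed power of $D$, we can now fix $K$ so large that Corollary \ref{cor:base} gives $\delta(L_0)\leq L_1^{-100}$. For large $d$, induction shows that
\[
\big(D^{L_{k-1}}L_k^{100}\big)^{100}\leq L_{k+1}\leq \mathrm e^{L_k}\quad\text{for }k\geq1,
\]
and also $L_1\leq \mathrm e^{L_0}$. We claim that
\begin{equation}\label{eq:ind}
\delta(L_k)\leq L_{k+1}^{-100}\qquad\text{for all }k\geq0.
\end{equation}

Suppose that this holds up to $k$. We apply Proposition \ref{prop:step} with $\lambda=L_k$ and $L=L_{k+1}$. We take $b=b_1$ if $k=0$, and $b=L_{k-1}$ if $k\geq1$. Then (H1) holds. Condition (H2) holds because
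\[
\sum_{t\leq L_k}t^6w_t\leq L_0^6+\sum_{j<k}L_{j+1}^6\delta(L_j)\leq L_0^6+1.
\]
For $k=0$, condition (H3) follows from Proposition \ref{prop:poly}(i) by summing over the $L_0$ possible lengths. For $k\geq1$, a piece that is not $b$-split is longer than $L_{k-1}$. Such pieces have total weight at most $\delta(L_{k-1})\leq L_k^{-100}$, which is (H3). We obtain $\delta(L_{k+1})\leq\exp(-L_k^3/2)\leq L_{k+2}^{-100}$, and \eqref{eq:ind} is proved. The proposition also gives $\eps(L_k)\to0$.

It follows that $\wt$ is a probability measure on the set of all pieces, and that the length has sixth moment at most $L_0^6+1$. Let $\beta_\infty=\lim_n\beta_n$. By Lemma \ref{lem:renewal}(b) and \eqref{eq:ind}, we have $\beta_{L_k}-\beta_\infty\leq2L_{k+1}^{-99}$. So the probability that the infinite path $X$ has no regeneration time in $[1,L_k]$ is at most
\[
\eps(L_k)+2L_kL_{k+1}^{-99}.
\]
Hence the first regeneration time $\tau$ is almost surely finite, $\P[\tau>L_0]=o(1)$ as $d\to\infty$, and $\beta_\infty>0$.

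Consider the event that $X[0,\tau]$ is a given possible path $\omega^0$, and that the next $k$ regeneration times cut out the pieces $\omega^1,\dots,\omega^k$. Its probability is $\wt(\omega^0)\cdots\wt(\omega^k)\beta_\infty$. Therefore, after time $\tau$, the walk is a concatenation of independent pieces with law $\wt$. By the strong law of large numbers,
\[
\frac{X_t}{t}\longrightarrow v:=\frac{\sum_\omega\wt(\omega)(\omega_{|\omega|}-\omega_0)}{\sum_\omega\wt(\omega)|\omega|}\qquad\text{almost surely},
\]
where the sums run over all pieces. Every piece increases the level, so $v\neq0$.

Finally we estimate $v$. Let $t=D^K$. The vectors $\omega_{|\omega|}-\omega_0-|\omega|v$ are centered, and their Euclidean norms have second moment $O(L_0^2)$. We apply Kolmogorov's inequality to the first $t$ of them, and Markov's inequality to the longest of the first $t$ pieces. This gives $|X_t-tv|_\infty\leq CL_0\sqrt t$ with probability at least $1/2$. Comparing with Proposition \ref{prop:poly}(ii), we get
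\[
|v-u|_\infty\leq CL_0D^{-K/2}\leq D^{-5}.
\]
Since $u=D^{-4}c(\sigma)+O(D^{-5})$, the proof is complete.
\end{proof}

\end{document}
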